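\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sharp inequalities for conjugate functions]{A duality principle for sharp inequalities for conjugate functions and the Riesz projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a duality theorem which expresses the best constant in every homogeneous inequality between the analytic and co-analytic parts of a complex function as a supremum over three points of the plane. It gives the $L^p$ norm of $aI+bR_j$, where $R_j$ is a Riesz transform, for all complex $a,b$ and all dimensions. It also shows that the Hollenbeck--Verbitsky conjecture fails for $4/3<p<2$. The underlying reduction proves the conjecture of Brevig, Ortega-Cerd\`a, Seip and Zhao on the contractivity of the Riesz projection, disproves its proposed extension to polydiscs of dimension at least three, and extends Davis' weak-type inequality, with the same constant, to functions with values in a Hilbert space.
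\end{abstract}

\maketitle

\section{Introduction}

Best constants for the conjugate function are closely tied to sharp estimates for orthogonal martingales, and the two subjects share their main tool. An integral inequality is deduced from a pointwise bound by a special function with a suitable subharmonicity property. By a theorem of Cole (see \cite{Ga}, and \cite{HKV} for several variables), such a function exists whenever the inequality is true. That theorem does not tell us how to find the function or the constant. In practice one guesses the extremal example, builds a function which matches it, and verifies an elementary inequality that is often hard.

The method goes back to Pichorides \cite{Pi} and Cole. Ba\~nuelos and Wang \cite{BW} carried it over to orthogonal differentially subordinate martingales. Recently Ba\~nuelos and Os\k{e}kowski \cite{BO} gave a dual proof of that martingale estimate, based on a convex function satisfying a Monge--Amp\`ere inequality. Both proofs need an explicit special function. The same is true of the work on complex-valued functions, where the minorant lives on $\C^2$ and several basic questions have remained open.

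\smallskip

Let us fix the notation and recall what is known. The circle $\T$ carries its normalized measure, and $|A|$ is the measure of a set $A$. Let $P$ be the Riesz projection onto the frequencies $n\geq0$, let $Q=I-P$, and let $H$ be the conjugation operator. Put $p^*=\max\{p,p/(p-1)\}$. The following two identities were conjectured by Gohberg and Krupnik \cite{GK}. They were proved by Pichorides \cite{Pi} and by Hollenbeck and Verbitsky \cite{HV1}, respectively.

\begin{theorem}
For $1<p<\infty$ we have $\|H\|_{L^p\to L^p}=\cot\frac{\pi}{2p^*}$ and $\|P\|_{L^p\to L^p}=1/\sin\frac\pi p$.
\end{theorem}

We will be concerned with three problems which grew out of this result.

\smallskip

(i) \emph{Singular integral operators with constant coefficients.} One asks for the norm of $aP+bQ$ on $L^p$, where $a,b\in\C$; see the survey \cite{Kr}. Hollenbeck, Kalton and Verbitsky \cite{HKV} computed the norm of $aI+bH$ for real $a$ and $b$. To our knowledge the general case has been open.

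\smallskip

(ii) \emph{The Hollenbeck--Verbitsky conjecture.} Let $A_{p,s}$ be the best constant in
$$\big\|(|Pf|^s+|Qf|^s)^{1/s}\big\|_p\leq A_{p,s}\|f\|_p.$$
The conjecture of \cite{HV2} asserts, for $1<p<2$, that
\begin{equation}\label{HV}
A_{p,s}=\frac{2^{1/s}}{2\cos(\pi/2p)}\qquad\mbox{whenever }0<s\leq\sec^2\frac{\pi}{2p}.
\end{equation}
Kalaj \cite{Ka} treated $s=2$. Melentijevi\'c \cite{Me} proved \eqref{HV} for $1<p\leq4/3$, as well as its counterpart for $p\geq2$.

\smallskip

(iii) \emph{Contractivity.} Marzo and Seip \cite{MS} showed that $\|Pf\|_4\leq\|f\|_\infty$. Brevig, Ortega-Cerd\`a, Seip and Zhao \cite{BOSZ} conjectured that $P$ is a contraction from $L^q$ to $L^{4(1-1/q)}$ for every $q$. The cases known to us are $q=4/3$, $2$, $\infty$ and the limiting case $q=1$ from \cite{BLS}. Brevig, Llinares and Seip \cite{BLS} also proposed an extension to $\T^d$. For $q=\infty$ it says that the largest $r$ for which the Riesz projection of $\T^d$ is a contraction from $L^\infty$ to $L^r$, which we denote by $r_d$, equals $2+2/d$.

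\smallskip

The purpose of this paper is to develop a form of duality in which the special function does not have to be guessed, and to apply it to these problems. Fix $1<p<\infty$. We call a triple $(\zeta_1,\zeta_2,\zeta_3)\in\C^3$ \emph{admissible} if there is a triangle with angles $\alpha_1,\alpha_2,\alpha_3>0$ such that
\begin{equation}\label{adm}
\Im(\zeta_2-\zeta_1)=\frac{\pi-\alpha_3}{p},\qquad \Im(\zeta_3-\zeta_2)=\frac{\pi-\alpha_1}{p}.
\end{equation}

\begin{theorem}\label{three}
Let $F:\C^2\to\R$ be continuous, and assume that $F(\lambda z,\lambda w)=|\lambda|^pF(z,w)$ for all $\lambda\in\C$. Then
\begin{equation}\label{ineq}
\int_\T F(Pf,Qf)\geq0\qquad\mbox{for all }f\in L^p(\T)
\end{equation}
if and only if
\begin{equation}\label{cond}
\sum_{j=1}^3\sin\alpha_j\,F(e^{\zeta_j},e^{-\zeta_j})\geq0\qquad\mbox{for all admissible triples.}
\end{equation}
\end{theorem}

Thus every best constant of this type is the value of a problem in six real variables. Taking $F(z,w)=C|z+w|^p-|az+bw|^p$, we get an answer to (i).

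\begin{corollary}\label{norm}
For all $a,b\in\C$ and $1<p<\infty$,
\begin{equation}\label{formula}
\|aP+bQ\|_{L^p\to L^p}^p=\sup\frac{\sum_{j=1}^3\sin\alpha_j\,|ae^{\zeta_j}+be^{-\zeta_j}|^p}{\sum_{j=1}^3\sin\alpha_j\,|e^{\zeta_j}+e^{-\zeta_j}|^p},
\end{equation}
where the supremum is taken over all admissible triples.
\end{corollary}

We do not evaluate this supremum in closed form. When $\alpha_2\to0$, a triple degenerates to a pair of points with equal weights, whose imaginary parts differ by $\pi/p$. Such pairs correspond to the classical test functions with a single power singularity, and they give the sharp constants in \cite{Pi,HV1,HKV}. The next result shows that the third point cannot be dispensed with, and it settles (ii) in the remaining range of $p$.

\begin{theorem}\label{two}
\emph{(a)} If $p>1$ is close enough to $1$, then for $a=p$ and $b=2-p$ the supremum in \eqref{formula} is strictly larger than the corresponding supremum over pairs.

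\emph{(b)} For every $4/3<p<2$, the identity \eqref{HV} fails for $s=\sec^2\frac{\pi}{2p}$ and for all sufficiently close smaller values of $s$.
\end{theorem}

Problem (iii) is not homogeneous in the above sense, but it yields to the same reduction.

\begin{theorem}\label{contr}
\emph{(a)} For $1<q\leq\infty$ we have
\begin{equation}\label{mainin}
\|Pf\|_{4(1-1/q)}\leq\|f\|_q,\qquad f\in L^q(\T),
\end{equation}
and the exponent on the left cannot be increased.

\emph{(b)} We have $r_2=3$, but $r_d>2+2/d$ for every $d\geq3$.
\end{theorem}

The optimality of the exponent in (a) and the bound $r_2\leq3$ are already in \cite{MS,BOSZ,BLS}. We do not determine $r_d$ for $d\geq3$.

Finally, the reduction applies to weak-type estimates. Davis \cite{Da} and Janakiraman \cite{Ja} found the best weak-type $(p,p)$ constants of $H$, $1\leq p\leq2$, on real-valued functions. Their recent extension to Riesz transforms \cite{BHV1,BHV2} also concerns real-valued functions. We show that for $H$ the constants do not change for complex-valued functions, or in any Hilbert space.

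\smallskip

The paper is organized as follows. Section 2 describes the approach. Section 3 contains the proofs of Theorems \ref{three} and \ref{two}, and Section 4 the proof of Theorem \ref{contr}. The last section treats the Riesz transforms on $\R^d$ and the weak-type estimate.

\section{On the approach}

Every trigonometric polynomial can be written as $f=g+\bar h$, where $g=Pf$ and $h=\overline{Qf}$ are analytic polynomials and $h(0)=0$. Our method keeps only one piece of information about this pair, namely that the product $gh$ is analytic and vanishes at the origin.

\begin{proposition}\label{tool}
Let $F:\C^2\to\R$ be continuous. Suppose that $U$ is subharmonic on $\C$ and $F(z,w)\geq U(z\bar w)$ for all $z,w$. Then
$$\int_\T F(Pf,Qf)\geq U(0)$$
for every trigonometric polynomial $f$.
\end{proposition}

\begin{proof}
The function $U(gh)$ is subharmonic, and its value at the origin is $U(0)$. Hence $\int_\T F(g,\bar h)\geq\int_\T U(gh)\geq U(0)$.
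\end{proof}

Minorants depending only on the product were introduced by Hollenbeck and Verbitsky \cite{HV1}. What we add is that they suffice when $F$ is invariant under $(z,w)\mapsto(e^{i\theta}z,e^{i\theta}w)$. The reason is that multiplying $g$ and dividing $h$ by an outer function changes $|g/h|$ at will and preserves $gh$. So everything is decided by the function
\begin{equation}\label{psi}
\psi(\xi)=\inf\{F(z,w):z\bar w=\xi\}
\end{equation}
of one complex variable. For Theorem \ref{contr} we will show that $\psi$ is itself subharmonic. For Theorem \ref{three} we will decide, by duality, whether it has a subharmonic minorant.

\begin{remark}
Proposition \ref{tool} has a martingale form. Let $Z,W$ be bounded continuous complex martingales with $W_0=0$, whose bilinear brackets $[Z,Z]$, $[W,W]$ and $[Z,W]$ are constant. Then $ZW$ is a conformal martingale: its real and imaginary parts are orthogonal and have equal brackets. It\^o's formula and a mollification give $\E F(Z_t,\overline{W_t})\geq U(0)$.
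\end{remark}

Homogeneous subharmonic functions correspond to trigonometrically convex functions of the angle (see \cite{Le}), so we need a criterion for the existence of a trigonometrically convex minorant. Call a measure on $\R$ \emph{elementary} if it has one of the forms
$$\delta_a+\delta_{a+\pi},\qquad \sin\alpha_1\,\delta_a+\sin\alpha_2\,\delta_{a+\pi-\alpha_3}+\sin\alpha_3\,\delta_{a+\pi+\alpha_2},$$
where $a\in\R$ and $\alpha_1,\alpha_2,\alpha_3>0$ are the angles of a triangle. Each elementary measure annihilates the function $e^{i\varphi}$. Three points $a<b<c$ carry a measure of the second form exactly when $b-a<\pi$, $c-b<\pi$ and $c-a>\pi$.

\begin{lemma}\label{minorant}
Let $u:\R\to\R$ be a bounded function such that $\int u\,d\sigma\geq0$ for all elementary $\sigma$. Then there is a bounded continuous function $v\leq u$, having every period of $u$, such that $Re^{i\varphi}\mapsto Rv(\varphi)$ is convex on each sector of opening less than $\pi$.
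\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of continuous, compactly supported functions $y\geq0$ for which $y''+y$ is a finite linear combination of point masses. We split the argument into two steps. The first is a variant of the decomposition of a convex polygon into a Minkowski sum of triangles and segments.

\smallskip

\emph{Step 1. If $y\in\mathcal C$ and $\sigma=y''+y\geq0$, then $\int u\,d\sigma\geq0$.} We use induction on the number of atoms $a_1<\dots<a_n$ of $\sigma$; there is nothing to prove if $\sigma=0$. We have
\begin{equation}\label{green}
y(\varphi)=\int_{(-\infty,\varphi)}\sin(\varphi-a)\,d\sigma(a).
\end{equation}
If $a_1+\pi$ is an atom, put $\sigma_0=\delta_{a_1}+\delta_{a_1+\pi}$.

Suppose it is not. Then there is an atom in $(a_1,a_1+\pi)$, since otherwise $y$ would change sign at $a_1+\pi$. Let $a_j$ be the last such atom. By \eqref{green}, $y(a_j)>0$. A sinusoid which is positive at $a_j$ changes sign before $a_j+\pi$, so there is a next atom $a_{j+1}$, and $a_1+\pi<a_{j+1}<a_j+\pi$. In this case let $\sigma_0$ be the elementary measure carried by $a_1,a_j,a_{j+1}$.

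In both cases define $y_0$ from $\sigma_0$ by \eqref{green}. Since $\sigma_0$ annihilates $e^{i\varphi}$, the function $y_0$ vanishes to the right of the last atom of $\sigma_0$. Let $\e$ be the largest number such that $\sigma-\e\sigma_0\geq0$. We check that $y-\e y_0\geq0$. On $(-\infty,a_1+\pi]$ this follows from \eqref{green}, applied to $\sigma-\e\sigma_0$. From the last atom of $\sigma_0$ onwards the function equals $y$. In the second case there remains the interval $[a_j,a_{j+1}]$. It is shorter than $\pi$, and on it $y-\e y_0$ is a sinusoid which is nonnegative at both ends.

Thus $y-\e y_0\in\mathcal C$, and $\sigma-\e\sigma_0$ has fewer atoms than $\sigma$. The inductive hypothesis and $\int u\,d\sigma_0\geq0$ give the claim.

\smallskip

\emph{Step 2. Construction of $v$.} Put
$$v(\varphi)=\inf\Big\{\int u\,d\sigma\,:\,\sigma\geq0\mbox{ and }\sigma-\delta_\varphi=y''+y\mbox{ for some }y\in\mathcal C\Big\}.$$
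The choice $y=0$ gives $v\leq u$, and $v$ inherits the periods of $u$. Given $y$ and $\sigma$ as in the definition, add to $y$ the function equal to $\sin(\cdot-\varphi)$ on $[\varphi,\varphi+\pi]$ and to zero elsewhere. Step 1 then applies to $\sigma+\delta_{\varphi+\pi}$. Hence $v(\varphi)\geq-u(\varphi+\pi)$, and $v$ is bounded.

Let $a<\varphi<b$ with $b-a<\pi$, and write $e^{i\varphi}=se^{ia}+te^{ib}$ with $s,t>0$. Let $y_1$ equal $s\sin(\cdot-a)$ on $[a,\varphi]$, $t\sin(b-\cdot)$ on $[\varphi,b]$, and zero elsewhere. Then $y_1\in\mathcal C$ and $y_1''+y_1=s\delta_a+t\delta_b-\delta_\varphi$. If $y_a,y_b$ are competitors for $v(a),v(b)$, then $y_1+sy_a+ty_b$ is a competitor for $v(\varphi)$. Therefore $v(\varphi)\leq sv(a)+tv(b)$. This is the required convexity, and it implies that $v$ is continuous.
\end{proof}

\section{Proof of Theorems \ref{three} and \ref{two}}

Throughout this section we write $\widehat F(\zeta)=F(e^\zeta,e^{-\zeta})$. This function has period $i\pi$.

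\begin{proof}[The condition \eqref{cond} implies \eqref{ineq}]
Letting $\alpha_2\to0$ with $\alpha_1=\alpha_3$, we see that $\widehat F(\zeta)+\widehat F(\zeta')\geq0$ whenever $\Im(\zeta'-\zeta)=\pi/p$. Define
$$u(\varphi)=\inf_{t\in\R}\widehat F(t+i\varphi/p).$$
This function has period $p\pi$ and is bounded from above. It is bounded from below because $u(\varphi)\geq-u(\varphi+\pi)$. The real parts of an admissible triple are arbitrary, so $u$ satisfies the assumption of Lemma \ref{minorant}. Let $v$ be the resulting minorant, and put
$$U(\rho e^{2i\theta})=\rho^{p/2}v(p\theta),\qquad\rho\geq0.$$
This is a well-defined continuous function on $\C$. Away from the origin it is locally a convex function of a branch of $\xi^{p/2}$, and so it is subharmonic. The origin is a removable singularity.

If $zw\neq0$, then $(z,w)=\lambda(e^\zeta,e^{-\zeta})$ for some $\lambda\in\C$ and $\zeta=t+i\theta$. Then $z\bar w=|\lambda|^2e^{2i\theta}$, and
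\begin{equation}\label{maj}
F(z,w)=|\lambda|^p\widehat F(\zeta)\geq|\lambda|^pv(p\theta)=U(z\bar w).
\end{equation}
By continuity $F(z,w)\geq U(z\bar w)$ on all of $\C^2$. Proposition \ref{tool} gives \eqref{ineq} for trigonometric polynomials. The general case follows by density, since $P$ is bounded on $L^p$.
\end{proof}

\begin{proof}[The inequality \eqref{ineq} implies \eqref{cond}]
Fix an admissible triple $\zeta_j=t_j+i\theta_j$. Identify $\T$ with $(-\pi,\pi]$, and for small $\e>0$ consider the arcs
$$I_1=(-\pi,-\e),\qquad I_2=(-\e,\e),\qquad I_3=(\e,\pi).$$
Let $\vartheta$ and $\tau$ be the step functions equal to $\theta_j$ and $t_j$ on $I_j$. Introduce the outer functions
$$G=\exp(i\vartheta-H\vartheta),\qquad E=\exp(\tau+iH\tau).$$
The conjugate of the indicator of an arc $(a,b)$ is $\frac1\pi\log\big|\sin\frac{x-a}2\big/\sin\frac{x-b}2\big|$. Hence, by \eqref{adm},
$$|G(e^{ix})|^p=\frac{|\cos\frac x2|^{1+\alpha_2/\pi}}{|\sin\frac{x+\e}2|^{1-\alpha_3/\pi}\,|\sin\frac{x-\e}2|^{1-\alpha_1/\pi}}.$$
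This is integrable, so $G$ belongs to the Hardy space $H^p$. Put $m_j=\int_{I_j}|G|^p$ and $m=m_1+m_2+m_3$. As $\e\to0$, the denominator tends to $|\sin\frac x2|^{1+\alpha_2/\pi}$, and $m\to\infty$ by Fatou's lemma. On the other hand,
$$\Big|\sum_jm_je^{ip\theta_j}\Big|=\Big|\int_\T G^p\Big|=|G(0)|^p=1.$$
The only probability vector which annihilates the three numbers $e^{ip\theta_j}$ is proportional to $(\sin\alpha_j)_j$. Therefore $m_j/m\to\sin\alpha_j/\sum_k\sin\alpha_k$.

Now let $g=GE$ and $h=G/E$; both belong to $H^p$. On $I_j$ we have $(g,\bar h)=\lambda(e^{\zeta_j},e^{-\zeta_j})$ with $\lambda=|G|e^{iH\tau}$. Consequently,
$$\int_\T F(g,\bar h)=\sum_jm_j\widehat F(\zeta_j).$$
For $f=g+\bar h$, the pair $(Pf,Qf)$ differs from $(g,\bar h)$ by a constant vector $c$ which stays bounded as $\e\to0$. By homogeneity and continuity, for each $\delta>0$ we have $|F(X+c)-F(X)|\leq\delta|X|^p+C_\delta$ for all $X\in\C^2$. Hence $\int_\T F(Pf,Qf)=\sum_jm_j\widehat F(\zeta_j)+o(m)$. Dividing \eqref{ineq} by $m$ and letting $\e\to0$, we obtain \eqref{cond}.
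\end{proof}

\begin{proof}[Proof of Theorem \ref{two} (a)]
Put $\eta=p-1$, so that $ae^\zeta+be^{-\zeta}=2(\cosh\zeta+\eta\sinh\zeta)$. For $p<2$ the triple $(-i\pi/2,0,i\pi/2)$ is admissible, with $\alpha_2=\pi\eta$ and $\alpha_1=\alpha_3$. The corresponding ratio in \eqref{formula} equals
$$1+\frac{\eta^p}{\sin(\pi\eta/2)},$$
which tends to $1+2/\pi$ as $p\to1$.

Suppose that along a sequence $p\to1$ there are pairs $(\zeta_1,\zeta_2)$, with $\Im(\zeta_2-\zeta_1)=\pi/p$, for which the ratios
$$\frac{\sum_{j=1}^2|\cosh\zeta_j+\eta\sinh\zeta_j|^p}{\sum_{j=1}^2|\cosh\zeta_j|^p}$$
have lower limit at least $1+2/\pi$. Since $|\sinh\zeta|\leq1+|\cosh\zeta|$, Minkowski's inequality forces $\cosh\zeta_j=O(\eta)$ for both $j$. Thus $\zeta_j\equiv i\pi/2+\eta y_j$ modulo $i\pi$, with bounded $y_j$, and $\Im(y_1-y_2)=\pi/p$ for small $\eta$. Pass to a subsequence along which the $y_j$ converge, and keep the same letters for the limits. Then $\Im(y_1-y_2)=\pi$, and the ratios tend to
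$$\frac{|y_1+1|+|y_2+1|}{|y_1|+|y_2|}<1+\frac{2}{|y_1|+|y_2|}\leq1+\frac2\pi.$$
The first inequality is strict because $y_1,y_2$ are not both real. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two} (b)]
Let $\theta_0=\pi/(2p)$ and $s=\sec^2\theta_0>2$. Take $F(z,w)=A^p|z+w|^p-(|z|^s+|w|^s)^{p/s}$, where $A$ is the constant in \eqref{HV}. We will find a triple for which the sum in \eqref{cond} is negative. By continuity, the same triple then works for all nearby values of $s$.

\smallskip

\emph{Step 1. A local expansion.} For $\zeta=t+i\theta$ put $x=\sinh^2t$, so that $|\cosh\zeta|^2=x+\cos^2\theta$. Define
\begin{align*}
\Gamma(x,\theta)&=2^{-p/s}\widehat F(\zeta)-\tan\theta_0\cos p\theta\\
&=\big(s(x+\cos^2\theta)\big)^{p/2}-(\cosh st)^{p/s}-\tan\theta_0\cos p\theta.
\end{align*}
Elementary measures annihilate the cosine, so we may test \eqref{cond} with $\Gamma$ in place of $\widehat F$. We have $\Gamma(0,\pm\theta_0)=0$. Since $t^2=x-x^2/3+O(x^3)$,
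$$\frac ps\log\cosh st=p\Big(\frac{sx}2-\frac{sx^2}6-\frac{s^3x^2}{12}\Big)+O(x^3).$$
Using this and $\tan^2\theta_0=s-1$, we find that the gradient of $\Gamma$ vanishes at $(0,\theta_0)$ and
$$\Gamma(x,\theta_0+\delta)=c_1x^2+c_2x\delta+c_3\delta^2+O(x^3+|\delta|^3),$$
where
$$c_1=\frac{ps(s-1)(s-2)}{12},\quad c_2=\frac{p(2-p)s\sqrt{s-1}}2,\quad c_3=\frac p2\big((p-1)(s-1)-1\big).$$
Note that $c_1,c_2>0$.

\smallskip

\emph{Step 2. We have $c_2^2>4c_1c_3$.} This is the inequality
$$3(2-p)^2s>2(s-2)\big((p-1)(s-1)-1\big).$$
Put $\kappa=2/p-1\in(0,1/2)$, $c=\sin(\pi\kappa/2)$ and $\gamma=c/\kappa$. Then $s=2/(1-c)$, and the inequality becomes $3\kappa^2(1-c)>(1+\kappa)c(c-\kappa)$, that is,
\begin{equation}\label{elem}
\gamma^2-\gamma+c\gamma+2c<3.
\end{equation}
For $\kappa=1/2$ we have $c=1/\sqrt2$ and $\gamma=\sqrt2$, and the two sides are equal. So it suffices to show that the left-hand side increases with $\kappa$ on $(0,1/2]$. The product $c\gamma=\sin^2(\pi\kappa/2)/\kappa$ increases, because $\tan y<2y$ on $(0,\pi/4]$. Next, $1<\gamma\leq\pi/2$. The derivative of $\sin y/y$ is at least $-y/3$, so $\gamma'\geq-\pi^3/48$. Hence
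$$(\gamma^2-\gamma+2c)'\geq-\frac{(\pi-1)\pi^3}{48}+\frac\pi{\sqrt2}>0,$$
and \eqref{elem} follows.

\smallskip

\emph{Step 3. The triple.} Take a small $\delta<0$ and $x=-c_2\delta/(2c_1)>0$. By the previous steps, $\Gamma(x,\theta_0+\delta)<0$. Keep this point fixed, and let $\zeta_2$ be the corresponding complex number. For small $\e>0$, the triple $(-i\theta_0,\zeta_2,i(\theta_0+\e))$ is admissible, with $\alpha_2=p\e$. Since $\Gamma(0,-\theta_0)=0$ and $\Gamma(0,\theta_0+\e)=O(\e^2)$, the weighted sum of the three values of $\Gamma$ is
$$\sin(p\e)\,\Gamma(x,\theta_0+\delta)+O(\e^2).$$
This is negative for small $\e$.
\end{proof}

\section{Proof of Theorem \ref{contr}}

The case $q=2$ is trivial and the case $q=\infty$ follows by a limiting argument. So let $1<q<\infty$, $q\neq2$, and put
$$r=\frac{4(q-1)}q=q-\frac{(q-2)^2}q<q,\qquad F(z,w)=\frac{|z+w|^q}q-\frac{|z|^r}r.$$
Let $\psi$ be given by \eqref{psi}. Minimizing $x^q/q-x^r/r$ over $x>0$, we see that $\psi(0)=1/q-1/r<0$.

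Kiselman's minimum principle \cite{Ki} would show that $\psi$ is subharmonic if $F(g,\bar h)$ were plurisubharmonic. It is not. However, it is plurisubharmonic at the points where the infimum can be attained, and this turns out to be enough.

\begin{lemma}\label{sub}
The function $\psi$ is subharmonic on $\C$. On $\C\setminus\{0\}$ it is smooth and satisfies $\Delta\psi>0$.
\end{lemma}

\begin{proof}
\emph{Step 1. The Levi form.} Put $G(g,h)=F(g,\bar h)$. Consider a point where $g\neq0$ and $f=g+\bar h\neq0$, and let $\omega=f/|f|$. For $(k,l)\in\C^2$, the Laplacian of $\lambda\mapsto G(g+\lambda k,h+\lambda l)$ at $\lambda=0$ is
$$|f|^{q-2}\Big(2|k|^2+2|l|^2+(q-2)|\bar\omega k+\omega l|^2\Big)-r|g|^{r-2}|k|^2.$$
Completing the square and using the definition of $r$, we rewrite this as
\begin{equation}\label{levi}
q|f|^{q-2}\Big|\omega l+\frac{q-2}q\,\bar\omega k\Big|^2+r\big(|f|^{q-2}-|g|^{r-2}\big)|k|^2.
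\end{equation}
So the Levi form of $G$ is positive definite wherever $|f|^{q-2}>|g|^{r-2}$.

\smallskip

\emph{Step 2. Critical points.} For $\xi\neq0$ and $\tau\in\C$, let $K(\tau,\xi)=G(e^\tau,e^{-\tau}\xi)$. This depends on $\tau$ only through $t=\Re\tau$, and $\psi(\xi)=\inf_tK(t,\xi)$. Since $q>1$, the function $K$ is of class $C^1$ in $t$, and
$$K_t=|f|^{q-2}\big(|g|^2-|h|^2\big)-|g|^r,\qquad (g,h)=(e^t,e^{-t}\xi),$$
where the first term is zero if $f=0$. At a point where $K_t=0$ we therefore have $f\neq0$ and, since $h\neq0$,
$$|f|^{q-2}>|g|^{r-2}.$$
By Step 1, $K$ is smooth and strictly plurisubharmonic near such a point. In particular $K_{tt}>0$ there.

Thus every critical point of $K(\cdot,\xi)$ is a strict local minimum, and so there is at most one. Since $q>r$, we have $K\to\infty$ as $t\to\pm\infty$. Hence there is exactly one critical point $t(\xi)$, and it is the global minimum. By the implicit function theorem, $t(\xi)$ and $\psi$ are smooth on $\C\setminus\{0\}$.

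\smallskip

\emph{Step 3. Subharmonicity.} Fix $\xi_0\neq0$, and choose a complex affine function $\tau(\xi)$ with $\Re\tau(\xi)=t(\xi)+O(|\xi-\xi_0|^2)$. Since $K_t(t(\xi),\xi)=0$, we have
$$K(\tau(\xi),\xi)=\psi(\xi)+O(|\xi-\xi_0|^4).$$
The Laplacian of the left-hand side at $\xi_0$ is positive, by strict plurisubharmonicity. Hence $\Delta\psi(\xi_0)>0$.

It remains to consider the origin. For every $\xi$ we have $\psi(\xi)\leq F(1,\bar\xi)$, so $\limsup_{\xi\to0}\psi(\xi)\leq F(1,0)=\psi(0)$. For $\xi>0$ and $x>0$ we have $F(x,\xi/x)\geq F(x,0)$, so $\psi(\xi)\geq\psi(0)$. Thus $\psi(0)=\limsup_{\xi\to0}\psi(\xi)$, and the removable singularity theorem completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{mainin}]
Proposition \ref{tool}, with $U=\psi$, gives
$$\frac{\|f\|_q^q}q-\frac{\|Pf\|_r^r}r\geq\frac1q-\frac1r$$
for trigonometric polynomials, and by density for all $f\in L^q$. If $\|f\|_q=1$, this says that $\|Pf\|_r\leq1$.

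To see that $r$ cannot be increased, take $f=1+\e\big(e^{ix}+(2/q-1)e^{-ix}\big)$. Then $\|f\|_q=1+r\e^2/4+o(\e^2)$, while $\|Pf\|_s=1+s\e^2/4+o(\e^2)$ for every $s>0$. For $q=\infty$ the optimality is proved in \cite{MS}.
\end{proof}

For part (b) we need a stability estimate, which comes from the strict positivity of $\Delta\psi$.

\begin{lemma}\label{stab}
For each $\e>0$ there is $c=c(q,\e)>0$ such that for all $f\in L^q(\T)$,
$$\frac{\|Pf\|_r^r-1}r\leq\frac{\|f\|_q^q-1}q-c\,\big|\{|Qf|>\e\}\big|.$$
\end{lemma}

\begin{proof}
Choose $\rho>0$ so small that $\psi(\xi)\leq\psi(0)/2$ for $|\xi|\leq2\rho$ and $(2\rho/\e)^r/r\leq|\psi(0)|/4$. Let $\Lambda\geq0$ be a smooth radial function which vanishes for $|\xi|\leq\rho$, and is harmonic and at least $1$ for $|\xi|\geq2\rho$. By Lemma \ref{sub}, the function $U=\psi-c_0\Lambda$ is subharmonic for some $c_0>0$.

The difference $F(z,w)-U(z\bar w)$ is nonnegative. Suppose that $|w|>\e$. If $|z\bar w|\geq2\rho$, the difference is at least $c_0$. Otherwise $|z|<2\rho/\e$, so $F(z,w)\geq\psi(0)/4$ and the difference is at least $|\psi(0)|/4$. Integrating as in Proposition \ref{tool}, we get the claim for polynomials. The general case follows by density and Fatou's lemma.
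\end{proof}

\begin{proof}[Proof of Theorem \ref{contr} (b)]
The Riesz projection of $\T^d$ is $\mathbf P=P_1\cdots P_d$, where $P_j$ acts in the $j$th variable. By \eqref{mainin} and H\"older's inequality in the other variables, each $P_j$ is a contraction from $L^q(\T^d)$ to $L^{4-4/q}(\T^d)$. The increasing map $q\mapsto4-4/q$ sends $\infty$ to $4$ and $2+2/j$ to $2+2/(j+1)$. So $r_2\geq3$, and it is enough to prove that $r_2\leq3$ and $r_3>8/3$.

Every function in the unit ball of $L^\infty$ is the average of two unimodular functions. We may therefore assume that $|f|=1$. Put
$$k=f-\mathbf Pf,\qquad v=\bar fk,\qquad\eta=\|k\|_2^2.$$
Then $|\mathbf Pf|=|1-v|$ and $\int v=\eta$. Below, $c$ and $C$ denote positive absolute constants.

\smallskip

\emph{Step 1. A Taylor expansion.} For fixed $s$ and small $v$,
\begin{equation}\label{taylor}
|1-v|^s=1-s\Re v+\frac s2|v|^2+\frac{s(s-2)}2(\Re v)^2+O(|v|^3).
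\end{equation}
On $\T^2$ take $f=e^{i(x_1+x_2)}\exp\big(i\e\cos(x_1-x_2)\big)$. Then $v=-\frac{\e^2}4\cos2(x_1-x_2)+O(\e^3)$, so $\int|\mathbf Pf|^s=1+\frac12s(s-3)\eta+o(\eta)$. Hence $r_2\leq3$.

From now on $d=3$. For $s=14/5$, the expansion \eqref{taylor} and the trivial bound for large $v$ give
$$\int|\mathbf Pf|^s\leq1-\frac{s(3-s)}2\,\eta+C\int|k|^3.$$
Thus either $\|\mathbf Pf\|_{14/5}\leq1$, or
\begin{equation}\label{cubic}
\int|k|^3\geq c\eta.
\end{equation}
We may assume that \eqref{cubic} holds.

\smallskip

\emph{Step 2. Fourth moments.} Let $f_0=f$, $f_j=P_jf_{j-1}$ and $k_j=f_{j-1}-f_j$. The functions $k_j$ are orthogonal and $k=k_1+k_2+k_3$. In one variable, if $\phi=g+\bar h\in L^4$ with $g=P\phi$, then $\int g^2h^2=0$. Expanding $\phi^2$, we get
$$\int h^2\phi^2=2\int|h|^2h\phi-\int|h|^4,\qquad\mbox{and hence}\qquad\int|h|^4\leq6\int|h|^2|\phi|^2.$$
Apply this to $f_{j-1}$ in the $j$th variable, and use $|f_{j-1}|\leq1+\sum_{i<j}|k_i|$. By induction on $j$ and the Schwarz inequality, $\int|k_j|^4\leq C\eta$. Therefore
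\begin{equation}\label{fourth}
\int|k|^4\leq C\eta,\qquad\int|\mathbf Pf|^4\leq1+C\eta.
\end{equation}
The second bound follows from $|1-v|^4\leq1-4\Re v+C(|v|^2+|v|^4)$.

\smallskip

\emph{Step 3. A gain at the exponent $8/3$.} The set $\{|k|\leq3\e\}$ contributes at most $3\e\eta$ to the integral in \eqref{cubic}. So for a small absolute $\e$, the estimates \eqref{cubic} and \eqref{fourth} and H\"older's inequality give $|\{|k|>3\e\}|\geq c\eta$. Consequently,
\begin{equation}\label{large}
\sum_{j=1}^3\big|\{|k_j|>\e\}\big|\geq c\eta.
\end{equation}
For the first projection we use the argument of \cite{MS}. If $\phi=g+\bar h$ is a unimodular function of one variable, then
$$\|g\|_4^4+\|h\|_4^4=\|g^2-\bar h^2\|_2^2=\|g-\bar h\|_2^2=1.$$
Hence $\int|f_1|^4\leq1-\e^4|\{|k_1|>\e\}|$. Next apply Lemma \ref{stab} to $f_1$ in the second variable with $q=4$, and to $f_2$ in the third variable with $q=3$. Integrating in the remaining variables, adding the estimates and using \eqref{large}, we obtain
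$$\int|\mathbf Pf|^{8/3}\leq1-c\eta.$$
Combine this with \eqref{fourth}, and take $\theta=c/(c+C)$. H\"older's inequality gives
$$\int|\mathbf Pf|^{8/3+4\theta/3}\leq(1-c\eta)^{1-\theta}(1+C\eta)^\theta\leq1.$$
Thus $r_3\geq\min\{14/5,\,8/3+4\theta/3\}>8/3$.
\end{proof}

\section{The Hilbert and Riesz transforms}

Let $R_j$ be the Riesz transform on $\R^d$, with the multiplier $-i\xi_j/|\xi|$. For $d=1$ this is the Hilbert transform. Iwaniec and Martin \cite{IM} showed that $R_j$ has the same norm as $H$. Their argument, combined with Theorem \ref{three}, gives the following result.

\begin{theorem}
Let $d\geq1$, $1<p<\infty$ and $a,b\in\C$. The norm of $aI+bR_j$ on $L^p(\R^d)$ equals the norm of $(a-ib)P+(a+ib)Q$ on $L^p(\T)$, and hence it is given by \eqref{formula}.
\end{theorem}

\begin{proof}
Let $N$ be the norm on the circle. By de Leeuw's theorem \cite{dL}, if an $L^p(\R^d)$ multiplier is continuous at the points $(n+\frac12)e_j$, $n\in\mathbb Z$, then its values at these points form an $L^p(\T)$ multiplier of no larger norm. This gives the lower bound $N$.

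For the upper bound, first let $d=1$. Take
$$F(z,w)=N^p|z+w|^p-|(a-ib)z+(a+ib)w|^p,$$
and let $U$ be the minorant from \eqref{maj}. Suppose that the Fourier transform of $f$ belongs to $C_0^\infty(\R\setminus\{0\})$; such functions are dense in $L^p(\R)$. Then $f=g+\bar h$, where $g,h$ are Schwartz functions whose analytic extensions to the upper half-plane are bounded and decay exponentially in $y=\Im z$. The function $U(gh)$ is bounded and subharmonic there, so
$$y\,U\big(g(iy)h(iy)\big)\leq\frac1\pi\int_\R\frac{y^2}{x^2+y^2}\,U\big(g(x)h(x)\big)\,dx.$$
Letting $y\to\infty$, we get $0\leq\int_\R U(gh)\leq\int_\R F(g,\bar h)$. This is the desired estimate.

For general $d$, let $\nu$ be the probability measure on the unit sphere with density proportional to $\max\{\theta_j,0\}$. Then $\xi_j/|\xi|=\int\operatorname{sign}(\theta\cdot\xi)\,d\nu(\theta)$. Thus $aI+bR_j$ is an average of one-dimensional operators, each of norm at most $N$.
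\end{proof}

We turn to the weak-type estimate. Let $(B^1,B^2)$ be a planar Brownian motion started at the origin, and for $y\in\R$ let $\tau_y=\inf\{t:|y+B^2_t|\geq1\}$. The best constant of Davis \cite{Da} and Janakiraman \cite{Ja} is $K_p=1/\E|B^1_{\tau_0}|^p$. In particular $K_1=1.347\ldots$.

\begin{theorem}
Let $1\leq p\leq2$, and let $\mathcal H$ be a real or complex Hilbert space. Then for all $f\in L^p(\T;\mathcal H)$,
$$\big|\{|Hf|\geq1\}\big|\leq K_p\|f\|_p^p.$$
The constant is the best possible.
\end{theorem}

\begin{proof}
The sharpness is known already for real-valued $f$. By the usual density and scaling arguments, we may assume that $f$ is a trigonometric polynomial with values in $\R^n$. We use the special function of the real case,
$$V(x,y)=\E|x+B^1_{\tau_y}|^p.$$
It is harmonic in the strip $|y|<1$, equals $|x|^p$ outside it, and is at least $|x|^p$ everywhere. Hence it is subharmonic. It is even in each variable and convex in $x$, and therefore concave in $y$ within the strip. In particular $V(x,0)\geq V(0,0)=1/K_p$.

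For $|y|<1$ we have two upper bounds:
\begin{equation}\label{Vb}
V(x,y)\leq|x|^p+V(0,0),\qquad V(x,y)\leq(x^2+1-y^2)^{p/2}.
\end{equation}
The first follows from the symmetry of $B^1_{\tau_y}$, the inequality $|x+u|^p+|x-u|^p\leq2|x|^p+2|u|^p$, and the bound $V(0,y)\leq V(0,0)$. The second follows from Jensen's inequality and $\E\tau_y=1-y^2$.

Since $V$ is even, $U(\xi)=V(\sqrt\xi)$ is a well-defined subharmonic function on $\C$. The role of the product $gh$ is now played by
$$\xi=\sum_{j=1}^n(f_j+iHf_j)^2=|f|^2-|Hf|^2+2i\langle f,Hf\rangle.$$
This is an analytic polynomial with $\xi(0)=|\int_\T f|^2\geq0$. Hence $\int_\T U(\xi)\geq V(0,0)$.

Write $\sqrt\xi=x+iy$. We have $x^2-y^2=|f|^2-|Hf|^2$ and $x^2+y^2=|\xi|\leq|f|^2+|Hf|^2$. So there is $\sigma\geq0$ such that
$$|f|^2=x^2+\sigma,\qquad|Hf|^2=y^2+\sigma.$$
We distinguish three cases.

If $|Hf|<1$, then $|y|<1$, and the first bound in \eqref{Vb} gives $U(\xi)\leq|f|^p+V(0,0)$.

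If $|y|\geq1$, then $U(\xi)=|x|^p\leq|f|^p$.

If $|y|<1\leq|Hf|$, then $\sigma\geq1-y^2$, and the second bound in \eqref{Vb} gives $U(\xi)\leq|f|^p$.

Integrating over $\T$, we obtain
$$V(0,0)\leq\|f\|_p^p+V(0,0)\,\big|\{|Hf|<1\}\big|,$$
which is the assertion.
\end{proof}

\end{document}
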